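\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\supp}{\mathrm{supp}\,}
\newcommand{\ce}{\stackrel{c}{\hookrightarrow}}
\newcommand{\cs}{\stackrel{c}{\sim}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\cqd}{\hspace{10pt}\rule{5pt}{5pt}}
\newcommand{\head}[1]{\par\bigskip\noindent{\bf #1}\par\nopagebreak\medskip}
\newcommand{\st}[1]{\par\medskip{\bf #1}\ }

\begin{document}

\begin{center}
{\large\bf Banach spaces with unconditional bases\\ which are complemented in each other}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small {\bf Abstract.} We construct a continuum of pairwise non-isomorphic, uniformly convex Banach spaces with unconditional bases, each of which embeds complementably in all the others. The Schroeder-Bernstein Problem therefore has a negative answer for spaces with an unconditional basis. The family can be chosen so that isomorphism on it is a complete analytic equivalence relation, which answers a question of V. Ferenczi and E. M. Galego. More generally, any analytic equivalence relation and any analytic quasi-order containing it reduce simultaneously to isomorphism and to complemented embeddability, between subspaces spanned by subsequences of one unconditional basis.}

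\head{1. Introduction}

For Banach spaces $X$ and $Y$, the symbol $X\sim Y$ stands for isomorphism, $X\ce Y$ means that $Y$ has a complemented subspace isomorphic to $X$, and $X\cs Y$ means that $X\ce Y\ce X$. We put $\N=\{1,2,\dots\}$, and $\E$ denotes the average over independent signs $\varepsilon_i=\pm1$. The scalars are real, but the complex case needs no change.

A space $X$ has the {\em Schroeder-Bernstein Property} (SBP) if $Y\cs X$ implies $Y\sim X$. The first spaces without the SBP were found by Gowers \cite{G2} and by Gowers and Maurey \cite{GM}, and Koszmider \cite{Ko} later gave a $C(K)$ example. Starting from the spaces of \cite{GM}, Ferenczi and Galego obtained a continuum of pairwise non-isomorphic separable spaces in a single $\cs$-class (\cite{FG}, Theorem 3.9). We strengthen their theorem in two directions at once.

\head{1.1. The Schroeder-Bernstein Property and unconditional bases.}

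Must a space with an unconditional basis have the SBP? This is recorded as an open problem in \cite{FG}, and the case where both spaces have unconditional bases is raised in \cite{GM}; see \cite{C} for background. The earlier results that we know of are positive. Two unconditional bases, each permutatively equivalent to a subsequence of the other, are permutatively equivalent (Mityagin, W\'ojtowicz, Wojtaszczyk; see \cite{CK}). Kalton \cite{K} showed that if $X$ is countably primary with an unconditional basis, and $Y\cs X$ has an unconditional finite-dimensional decomposition, then $Y\sim X$. His hypothesis on $X$ is weakened in \cite{FG}, Theorem 2.10.

We show that the answer is negative. {\em There is a continuum of pairwise non-isomorphic, uniformly convex spaces with unconditional bases in a single $\cs$-class} (Corollary 4.5). One of them is isomorphic to its square.

\head{1.2. The complexity of isomorphism on a $\cs$-class.}

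For separable spaces the cardinality $2^{\aleph_0}$ cannot be increased. Problem 4.2 of \cite{FG} therefore asks how complex isomorphism can be, in the sense of Borel reducibility, among spaces which are all complemented in each other. Ferenczi, Louveau and Rosendal \cite{FLR} proved that isomorphism and $\cs$ are both complete analytic equivalence relations on the class of all separable spaces. They distinguish their spaces by $\ell_p$ subspaces, and this cannot separate two members of a $\cs$-class.

We prove that {\em isomorphism is already complete analytic on one $\cs$-class, and among its members with an unconditional basis}. In fact, every analytic equivalence relation $E$ and every analytic quasi-order $R\supset E$ are reduced to $\sim$ and $\ce$ by one and the same Borel map (Theorem 4.7). The inclusion $E\subset R$ is obviously necessary. Both results follow from our main result, Theorem 4.4.

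\medskip

In Section 2 we find a quantitative failure of the SBP for Hilbert spaces carrying finitely many weighted norms. In Section 3 we turn such objects into Banach spaces with unconditional bases, in a way that remembers all the weights. These spaces are assembled in Section 4. Section 5 contains remarks and problems, and two combinatorial lemmas are proved in an appendix.

Several ideas come from earlier work. Forcing operators to be almost diagonal, and then using the Fredholm index, is the strategy of \cite{G1} and \cite{GM}. Random finite-dimensional norms with few operators go back to Gluskin \cite{Gl}, and gluing such norms along exponents which tend to $2$ is done, for instance, by Szarek \cite{S}. Analytic sets are coded by tree spaces in \cite{AD} and \cite{FLR}, and the passage from ideals to general analytic relations is due to Rosendal \cite{R}.

\head{2. Hilbert spaces with finitely many weights.}

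\st{Definition 2.1.} An {\em $n$-system} is a space $H=\ell_2(\Gamma)$, with $\Gamma$ at most countable and possibly empty, together with weights $w_0,\dots,w_n:\Gamma\to[1,n^{3/2}]$, where $w_0=1$. We put $\|h\|_k=\|w_kh\|_{\ell_2}$. For an operator $T$ between $n$-systems, $\|T\|_k$ is its norm when both spaces carry their $k$-th norms, and $\tn{T}=\max_k\|T\|_k$.

Two $n$-systems $H$ and $H'$ are {\em $K$-close} if there are $T:H\to H'$ and $S:H'\to H$ with
$$\tn{T}\le K,\quad \tn{S}\le K,\quad \|\Id-ST\|_0\le 1/2,\quad \|\Id-TS\|_0\le1/2.$$

A non-zero system is never $K$-close to the zero system. Direct sums are defined by disjoint union of the index sets. We write $\one^a$ for the $a$-dimensional system whose weights are all equal to $1$, and $\one=\one^1$.

Let $G_n$ be the $n$-system with $\Gamma=\{1,\dots,n\}\times\N$ and, for $1\le k\le n$,
$$w_k(k,t)=\sqrt n\,\min(t,n),\qquad w_k(l,t)=1\quad(l\ne k).$$
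Thus $\Gamma$ consists of $n$ rays, and the $k$-th weight is large on the $k$-th ray only.

\st{Lemma 2.2.} {\it {\rm(a)} There is an isomorphism $T:G_n\oplus G_n\to G_n$ with $\tn{T}\le2$ and $\tn{T^{-1}}\le1$.

{\rm(b)} There are $\phi:\one\to G_n$ and $\psi:G_n\to\one$ with $\psi\phi=\Id$, $\tn{\phi}\le\sqrt2$ and $\tn{\psi}\le1$.}

\st{Proof.} (a) Send the unit vector $e_{(l,t)}$ of the first copy to $e_{(l,2t-1)}$, and that of the second copy to $e_{(l,2t)}$. Each weight is multiplied by a factor between $1$ and $2$.

(b) Let $v=n^{-1/2}\sum_{l=1}^ne_{(l,1)}$. Then $\|v\|_0=1$ and $\|v\|_k^2=(2n-1)/n\le2$ for $k\ge1$. Put $\phi(1)=v$ and $\psi(h)=\langle h,v\rangle$, and note that $|\psi(h)|\le\|h\|_0\le\|h\|_k$. \cqd

\medskip

So $G_n$ and $G_n\oplus\one$ are complemented in each other with constants independent of $n$. They are nevertheless far apart, because the extra dimension cannot be absorbed by any single ray.

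\st{Lemma 2.3.} {\it Let $K\ge1$, $n>4K^4$, and let $a\ne b$ be non-negative integers. Then $G_n\oplus\one^a$ and $G_n\oplus\one^b$ are not $K$-close.}

\st{Proof.} Suppose that $T:G_n\oplus\one^a\to G_n\oplus\one^b$ and $S$ are as in Definition 2.1. Then $T$ is invertible and $\|T^{-1}\|_0\le2K$. Put $\delta=K/\sqrt n$, so that $K\delta<1/2$. In either space, let $P_k$ be the coordinate projection onto the $k$-th ray, and $P'_k$ the one onto $\{(k,t):t\ge n\}$.

If $P_kh=0$ then $\|h\|_k=\|h\|_0$, so $\|Th\|_k\le K\|h\|_0$. Looking at the values of $w_k$ on the $k$-th ray, we get
$$\|P_kT(\Id-P_k)\|_0\le\delta,\qquad \|P'_kT(\Id-P_k)\|_0\le\delta/n,$$
and the same holds for $S$. Let $T_k=P_kTP_k$ and $S_k=P_kSP_k$. Then
$$P_k-S_kT_k=P_k(\Id-ST)P_k+P_kS(\Id-P_k)TP_k$$
has $\|\cdot\|_0$-norm at most $1/2+K\delta<1$, and so does $P_k-T_kS_k$. Hence $T_k$ is invertible on the range of $P_k$. It follows that $T'=\sum_kT_k$ is Fredholm of index $a-b$.

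On the other hand,
$$T-T'=\sum_{k=1}^nP_kT(\Id-P_k)+\Big(\Id-\sum_{k=1}^nP_k\Big)T.$$
This differs by a finite rank operator from $\Theta=\sum_kP'_kT(\Id-P_k)$, and $\|\Theta\|_0\le\delta<1/(2K)$. So $T'$ is a finite rank perturbation of the invertible operator $T-\Theta$. Its index is therefore $0$, a contradiction. \cqd

\head{3. From weighted Hilbert spaces to spaces with an unconditional basis.}

We shall take finitely many copies of a system and add them up by means of a hypergraph with no approximate symmetries. The next lemma is proved in the appendix.

\st{Lemma 3.1.} {\it Let $n\ge1$ and $M\ge2$ be integers and let $0<\beta\le1$. There exist a finite set $I$ and disjoint non-empty families $\LL_0,\dots,\LL_n$ of $M$-element subsets of $I$, whose members we call lines, with the following properties.

{\rm(a)} Two distinct lines have at most one common point.

{\rm(b)} Let $0\le k\le n$, let $D\subset I$ with $|D|\ge\beta|I|$, and let $\pi:D\to I$ be an injection without fixed points. Then there is $L\in\LL_k$ such that $|L\cap D|\ge M|D|/(2|I|)$ and $\pi(L\cap D)$ meets every line in at most one point.}

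\medskip

Every $D\subset I$ admits such an injection, so the lower bound on $|L\cap D|$ can be used without reference to $\pi$.

Fix these data, an exponent $1<q<2$ and an integer $1\le s\le M$. Put
$$\theta=1/q-1/2,\qquad c=(n+1)^{1/2}n^{3/2}.$$
Let $\A_k$ consist of all subsets of members of $\LL_k$ and all subsets of $I$ with at most $s$ elements. For a scalar function $y$ on $I$, let
$$\nu_k(y)=\max\Big\{\Big(\sum_l\|y|_{A_l}\|_{\ell_q}^2\Big)^{1/2}:\ A_1,A_2,\dots\in\A_k\hbox{ pairwise disjoint}\Big\}.$$
For an $n$-system $H$, let $F(H)$ be the space of functions $x:I\to H$ with the norm
$$\|x\|=\Big(\sum_{k=0}^n\nu_k\big((\|x(i)\|_k)_{i\in I}\big)^2\Big)^{1/2}.$$
The unit vectors, indexed by $I\times\Gamma$, form a $1$-unconditional basis of $F(H)$. An operator $T:H\to H'$, applied at each point of $I$, gives an operator $F(H)\to F(H')$ of norm at most $\tn{T}$. Also $F(H\oplus H')$ is the direct sum of $F(H)$ and $F(H')$, with contractive projections.

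Let $\rho_i:F(H)\to H$ be evaluation at $i$, and let $\iota_i:H\to F(H)$ be the inclusion of the $i$-th copy. For $T:F(H')\to F(H)$ we write $T_i=\rho_iT\iota_i$. Put $|x|=(\sum_i\|x(i)\|_0^2)^{1/2}$, a Hilbert norm. Using $\|y|_A\|_{\ell_q}\le|A|^\theta\|y|_A\|_{\ell_2}$, we obtain
\begin{equation}
|x|\le\|x\|\le cM^\theta|x|,\qquad \|\iota_ih\|\le c\|h\|_0,
\end{equation}
\begin{equation}
\|x\|\le cs^\theta|x|\quad\hbox{if $\supp x$ meets every line in at most one point}.
\end{equation}
Here $\supp x$ is the support in $I$. If it is contained in a member of $\LL_k$, then it meets each line of the other families at most once. Since $\nu_k\le\|\cdot\|_{\ell_q}$, in this case
\begin{equation}
\|x\|\le\Big(\sum_i\|x(i)\|_k^q\Big)^{1/q}+cs^\theta|x|.
\end{equation}
Finally, let $T$ be an operator from any Banach space into $F(H)$, let $A\in\A_k$, and let $(x_i)_{i\in A}$ be vectors in the domain of $T$. The usual averaging identity
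$$\sum_{i\in A}\iota_i\rho_iTx_i=\E\Big(\sum_{i\in A}\varepsilon_i\iota_i\rho_i\Big)T\Big(\sum_{i\in A}\varepsilon_ix_i\Big)$$
gives
\begin{equation}
\Big(\sum_{i\in A}\|\rho_iTx_i\|_k^q\Big)^{1/q}\le\|T\|\ \E\Big\|\sum_{i\in A}\varepsilon_ix_i\Big\|.
\end{equation}

We say that $W$ has {\em type $r$ with constant $\tau$} if $\E\|\sum\varepsilon_ix_i\|\le\tau(\sum\|x_i\|^r)^{1/r}$ for all finite families in $W$.

\st{Lemma 3.2.} {\it Let $n\in\N$, $1<q<r\le2$, $K,\tau\ge1$ and $0<\eta,\gamma<1$. One can choose $s$, $M$, $I$ and the lines so that, for all $n$-systems $H$ and $H'$, each of the following subsets of $I$ has fewer than $\gamma|I|$ elements.

{\rm(a)} $\{i:\|T_i\|_k>2\|T\|\}$, where $T:F(H')\to F(H)$ and $0\le k\le n$.

{\rm(b)} $\{i:\|\rho_iT\|>\eta\}$, where $T:W\to F(H)$, $\|T\|\le K$, and $W$ has type $r$ with constant $\tau$.

{\rm(c)} $\{i:\|\rho_iT-T_i\rho_i\|>\eta\}$, where $T:F(H')\to F(H)$ and $\|T\|\le K$.

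\noindent In {\rm(b)} and {\rm(c)} the target $H$ carries the norm $\|\cdot\|_0$.}

\st{Proof.} Choose an integer $m$ with $(2Kc/\eta)^{1/\theta}<\gamma m/4$, and put $\delta=\eta/(2m)$. Choose $s\ge m$ with $s^\theta>Kc/\delta$, and put $\beta=\gamma/(2s)$. Then take $M\ge s$ so large that $\mu=\beta M/2$ satisfies
\begin{equation}
\mu^\theta>Kcs^\theta/\delta,\qquad \mu^{1/q-1/r}>K\tau/\eta.
\end{equation}
Take $I$ and the lines from Lemma 3.1. In each case let $D$ be the set in question, and suppose that $|D|\ge\gamma|I|$.

\smallskip

(a) There is $L\in\LL_k$ such that $A=L\cap D$ has at least $\mu$ points. For $i\in A$ choose $h_i$ with $\|h_i\|_k=1$ and $\|T_ih_i\|_k>2\|T\|$. By (3) and (5), for all signs,
$$\Big\|\sum_{i\in A}\varepsilon_i\iota_ih_i\Big\|\le|A|^{1/q}+cs^\theta|A|^{1/2}\le2|A|^{1/q}.$$
This contradicts (4), applied to $x_i=\iota_ih_i$.

\smallskip

(b) Take $A=L\cap D$ with $L\in\LL_0$ and $|A|\ge\mu$, and unit vectors $x_i$ with $\|\rho_iTx_i\|_0>\eta$. By (4), $\eta|A|^{1/q}\le K\tau|A|^{1/r}$, contrary to (5).

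\smallskip

(c) We have $\rho_iT-T_i\rho_i=\rho_iT(\Id-\iota_i\rho_i)$. So for $i\in D$ there is $x_i$ with
$$\|x_i\|\le1,\qquad x_i(i)=0,\qquad \|\rho_iTx_i\|_0>\eta.$$
For a fixed $i$, order $I$ so that the function $a=\|x_i(\cdot)\|_0$ is non-increasing. Cut $I$ into consecutive blocks $B_1,B_2,\dots$ of $m$ points, the last one possibly shorter. Write $x_i=y_i+z_i$, where $y_i$ is the restriction of $x_i$ to $B_1$. The blocks belong to $\A_0$, and
$$\|a|_{B_{l+1}}\|_{\ell_2}\le m^{1/2}\min_{B_l}a\le m^{-\theta}\|a|_{B_l}\|_{\ell_q}.$$
Hence $|z_i|\le m^{-\theta}\nu_0(a)\le m^{-\theta}$.

Let $D_1=\{i\in D:\|\rho_iTz_i\|_0>\eta/2\}$. If $|D_1|\ge\gamma|I|/2$, there is $L\in\LL_0$ such that $A=L\cap D_1$ has at least $\gamma M/4$ points. By (4) and (1),
$$\frac\eta2|A|^{1/q}\le KcM^\theta\,\E\Big|\sum_{i\in A}\varepsilon_iz_i\Big|\le Kc(M/m)^\theta|A|^{1/2}.$$
This gives $|A|\le(2Kc/\eta)^{1/\theta}M/m<\gamma M/4$, which is absurd. So $D_2=D\setminus D_1$ has at least $\gamma|I|/2$ points.

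For $i\in D_2$ we have $\|\rho_iTy_i\|_0>\eta/2$, and $y_i$ has at most $m$ non-zero values. Thus there are $\pi(i)\ne i$ and $h_i\in H'$ with $\|h_i\|_0\le1$ and $\|\rho_iT\iota_{\pi(i)}h_i\|_0>\delta$. By (4),
\begin{equation}
\delta|A|^{1/q}\le K\,\E\Big\|\sum_{i\in A}\varepsilon_i\iota_{\pi(i)}h_i\Big\|\qquad(A\in\A_0,\ A\subset D_2).
\end{equation}
If $\pi$ were constant on a set of $s$ points, then (6) and (1) would give $\delta s^{1/q}\le Kcs^{1/2}$, contrary to the choice of $s$. Hence $\pi$ is injective on some $D_3\subset D_2$ with $|D_3|\ge|D_2|/s\ge\beta|I|$.

By Lemma 3.1 there is $L\in\LL_0$ such that $A=L\cap D_3$ has at least $\mu$ points and $\pi(A)$ meets every line at most once. Now (6) and (2) give $\delta|A|^{1/q}\le Kcs^\theta|A|^{1/2}$, contrary to (5). \cqd

\medskip

Given $r$, $K$ and $\tau$, call an operator {\em negligible} if it has the form $\Psi\Phi$, where $\|\Phi\|,\|\Psi\|\le K$ and the intermediate space has type $r$ with constant $\tau$.

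\st{Proposition 3.3.} {\it Let $n\in\N$, $1<q<r\le2$ and $K,\tau\ge1$. The parameters of $F$ can be chosen so that the following holds for all $n$-systems $H$ and $H'$. Suppose that $T:F(H)\to F(H')$ and $S:F(H')\to F(H)$ have norm at most $K$ and
$$\Id-ST=R+N,\qquad \Id-TS=R'+N',$$
where $\|R\|,\|R'\|\le1/8$ and $N,N'$ are negligible. Then $H$ and $H'$ are $2K$-close.}

\st{Proof.} Use Lemma 3.2 with $\eta=1/(8Kc)$ and $\gamma=1/(2n+8)$. Write $N=\Psi\Phi$ and $N'=\Psi'\Phi'$. Apply (a) to $T$ and $S$ for every $k$, and to $R$ and $R'$ for $k=0$. Apply (b) to $\Psi$ and $\Psi'$, and (c) to $T$ and $S$. This produces $2n+8$ exceptional sets, so some $i\in I$ lies in none of them. For this $i$ we have $\tn{T_i},\tn{S_i}\le2K$. Moreover
$$\Id-S_iT_i=R_i+(\rho_i\Psi)\Phi\iota_i+(\rho_iS-S_i\rho_i)T\iota_i,$$
so $\|\Id-S_iT_i\|_0\le1/4+2\eta Kc=1/2$. The estimate for $\Id-T_iS_i$ is the same. \cqd

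\head{4. Isomorphism and complemented embeddability between spaces with an unconditional basis.}

\head{4.1. Preliminaries.}

We regard spaces with a $1$-unconditional basis as lattices, and use the following facts from \cite{LT}.

\smallskip

(L1) A lattice with a lower $2$-estimate or a lower $3$-estimate with constant $1$ is $4$-concave, with an absolute constant (Theorem 1.f.7).

(L2) Let $1<r\le2$. A lattice which is $r$-convex with constant $d$ and $4$-concave with constant $d'$ has type $r$ with constant $Cd$, where $C$ depends only on $d'$. This follows from Maurey's inequality $\E\|\sum\varepsilon_ix_i\|\le C\|(\sum|x_i|^2)^{1/2}\|$ (Theorem 1.d.6). The $r$-convexity constant of a lattice is non-decreasing in $r$ (Proposition 1.d.5).

(L3) A lattice which is $3/2$-convex and $4$-concave has an equivalent uniformly convex lattice norm (Proposition 1.d.8 and Theorem 1.f.1).

\smallskip

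We identify subsets of $\N$ with points of $2^\N$. Fix an analytic ideal $\I$ on $\N$ containing the finite sets, and a closed set $\mathcal C\subset2^\N\times\N^\N$ whose projection is $\I$. Let
$$\Delta_j=\{(l,\alpha|j,\sigma|j):\ l\in\N,\ (\alpha,\sigma)\in\mathcal C,\ \alpha(j)=1\},\qquad\Delta=\bigcup_{j\in\N}\Delta_j.$$
Each $\Delta_j$ is countably infinite, and we say that its elements have {\em label} $j$. Write $t\preceq t'$ if $t$ and $t'$ have the same first coordinate and the two sequences in $t'$ extend those in $t$. The predecessors of an element form a chain, and labels strictly increase along chains. Let $\lambda(C)$ be the set of labels of a chain $C$. An infinite chain determines a point of $\mathcal C$, because $\mathcal C$ is closed. Consequently {\em the sets $\lambda(C)$ are exactly the members of $\I$}. For a finitely supported function $y$ on $\Delta$, put
$$\nu(y)=\sup\Big\{\Big(\sum_l\|y|_{C_l}\|_{\ell_2}^3\Big)^{1/3}:\ C_1,C_2,\dots\hbox{ pairwise disjoint chains}\Big\}.$$

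Let $n_j=65j^4$ and $q_j=2-1/(j+1)$. For each $j$, let $F_j$ be a construction as in Section 3 with $n=n_j$ and $q=q_j$. Its other parameters will be fixed after Lemma 4.1. Let $c_jM_j^{\theta_j}$ be the corresponding constant in (1), and put
$$d_1=1,\qquad d_j=\max_{i<j}c_iM_i^{\theta_i}\quad(j\ge2),\qquad V_j=F_j(\one).$$
Consider the finitely supported functions $u$ on $\Delta$ such that $u(t)\in V_j$ for $t\in\Delta_j$. Let $U$ be their completion under the norm $\|u\|=\nu((\|u(t)\|)_{t\in\Delta})$, and let $U_j\subset U$ be the part supported on $\Delta_j$.

For a sequence $\bH=(H_j)$, where $H_j$ is an $n_j$-system, define
$$X(\bH)=\Big(\sum_{j=1}^\infty F_j(H_j)\Big)_{\ell_2}\oplus_2U.$$
The unit vectors form a $1$-unconditional basis of $X(\bH)$. Let $P_j$ and $Q_j$ be the coordinate projections onto $F_j(H_j)$ and $U_j$, and let $W_j(\bH)$ be the range of $\Id-P_j-Q_j$.

\st{Lemma 4.1.} {\it The space $X(\bH)$ is $3/2$-convex and $4$-concave. There is an absolute constant $C_0\ge1$ such that $W_j(\bH)$ has type $q_{j+1}$ with constant $C_0d_j$.}

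\st{Proof.} The families $\A_k$ and the family of chains are closed under taking subsets. Hence each $\nu_k$ has a lower $2$-estimate and $\nu$ has a lower $3$-estimate, with constant $1$. By (L1) they are $4$-concave with an absolute constant. As suprema of $\ell_2(\ell_q)$ and $\ell_3(\ell_2)$ seminorms, they are respectively $q$-convex and $2$-convex with constant $1$.

The norm of $X(\bH)$ arises from these norms and from weighted $\ell_2$ norms by a bounded number of successive substitutions. Convexity and concavity constants at worst multiply under substitution. So $X(\bH)$ is $3/2$-convex, and $4$-concave with an absolute constant.

For $i>j$, every space $F_i(H)$ is $q_{j+1}$-convex with constant $1$. For $i<j$, it is $2$-convex with constant $d_j$ by (1), hence also $q_{j+1}$-convex with constant $d_j$. As $W_j(\bH)$ involves only indices $i\ne j$, it is $q_{j+1}$-convex with constant $d_j$. Now apply (L2). \cqd

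\medskip

Since $d_j$ depends only on $F_1,\dots,F_{j-1}$, we may choose the $F_j$ inductively. We take $F_j$ as in Proposition 3.3, with
$$n=n_j,\qquad q=q_j,\qquad r=q_{j+1},\qquad K=j,\qquad\tau=C_0d_j.$$

The next lemma says that $U$ remembers the ideal $\I$. It is proved in the appendix.

\st{Lemma 4.2.} {\it Let $J\subset\N$ and let $(u_j)_{j\in J}$ be a bounded family of finitely supported vectors $u_j\in U_j$. Suppose that, for some $\kappa>0$, $\|\sum_{j\in B}u_j\|\ge\kappa|B|^{1/2}$ for all finite $B\subset J$. Then $J\in\I$.}

\head{4.2. The main result.}

\st{Proposition 4.3.} {\it {\rm(a)} If $X(\bH)\sim X(\bH')$, then the set of $j$ for which $H_j$ and $H'_j$ are not $2j$-close belongs to $\I$.

{\rm(b)} If $X(\bH)\ce X(\bH')$, then $\{j:H_j\ne0,\ H'_j=0\}\in\I$.}

\st{Proof.} In both cases there are $T:X(\bH)\to X(\bH')$ and $S:X(\bH')\to X(\bH)$ with $ST=\Id$. Let $K$ bound their norms. Regard $T^{(j)}=P_jTP_j$ and $S^{(j)}=P_jSP_j$ as operators between $F_j(H_j)$ and $F_j(H'_j)$. On $F_j(H_j)$ we have $\Id-S^{(j)}T^{(j)}=R^{(j)}+N^{(j)}$, where
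$$R^{(j)}=P_jSQ_jTP_j,\qquad N^{(j)}=P_jS(\Id-P_j-Q_j)TP_j.$$
The operator $N^{(j)}$ factors through $W_j(\bH')$. By Lemma 4.1, for $j\ge K$ it is negligible for the parameters used to choose $F_j$.

We claim that $J=\{j:\|R^{(j)}\|>1/8\}$ belongs to $\I$. For $j\in J$, take a unit vector $x_j$ with $\|R^{(j)}x_j\|>1/8$. Truncating $Q_jTx_j$, we get a finitely supported $u_j\in U_j$ with $\|u_j\|\le K$ and $\|P_jSu_j\|>1/8$. For finite $B\subset J$, unconditionality gives
$$\frac{|B|^{1/2}}8\le\Big\|\sum_{j\in B}P_jSu_j\Big\|=\Big\|\E\Big(\sum_{j\in B}\varepsilon_jP_j\Big)S\Big(\sum_{j\in B}\varepsilon_ju_j\Big)\Big\|\le K\Big\|\sum_{j\in B}u_j\Big\|.$$
The claim follows from Lemma 4.2.

In case (a) we may assume that $TS=\Id$ as well. Exchanging $T$ and $S$ gives a second set $J'\in\I$. For $j\ge K$ outside $J\cup J'$, Proposition 3.3 shows that $H_j$ and $H'_j$ are $2j$-close.

In case (b), let $j\ge K$, $j\notin J$ and $H'_j=0$. Then Proposition 3.3 applies with $R'=N'=0$. So $H_j$ is $2j$-close to the zero system, that is, $H_j=0$. \cqd

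\st{Theorem 4.4.} {\it Let $\I$ be an analytic ideal on $\N$ containing the finite sets, and let $Z\subset\N$. There are a uniformly convex Banach space with a $1$-unconditional basis and subspaces $(X_A)_{A\subset\N}$, each spanned by a subsequence of the basis, such that:

{\rm(a)} $X_A\sim X_B$ if and only if $A\triangle B\in\I$;

{\rm(b)} $X_A\ce X_B$ if and only if $A\setminus(B\cup Z)\in\I$;

{\rm(c)} $X_\emptyset\sim X_\emptyset^2$.

\noindent The map $A\mapsto X_A$ is Borel for the Effros-Borel structure. If $Z=\N$, all the spaces $X_A$ are complemented in each other.}

\st{Proof.} Let $H_j^\emptyset=G_{n_j}$ for $j\in Z$, and $H_j^\emptyset=0$ otherwise. Let $H_j^A=H_j^\emptyset\oplus\one$ for $j\in A$, and $H_j^A=H_j^\emptyset$ otherwise. Put $X_A=X((H_j^A)_j)$.

Each $X_A$ is spanned by a subsequence of the basis of $X_\N$. By Lemma 4.1 and (L3), $X_\N$ has an equivalent uniformly convex norm for which the basis is $1$-unconditional. As the remaining assertions do not depend on this renorming, we keep the original norm. The set of $A$ for which $X_A$ meets a given open set is open, so $A\mapsto X_A$ is Borel.

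Write $V_A=(\sum_{j\in A}V_j)_{\ell_2}$. Then $X_{A\cup B}\sim X_A\oplus V_B$ whenever $A$ and $B$ are disjoint. Splitting $\Delta$ according to the first coordinate shows that $U=\ell_3(U^0)$, where $U^0$ is the part with first coordinate $1$. In particular $U\sim U^2$. The constants in Lemma 2.2 do not depend on $n$, so applying its operators in each $F_j$, $j\in Z$, gives
$$X_\emptyset\sim X_\emptyset^2,\qquad V_Z\ce X_\emptyset.$$
This proves (c), and shows that $X_B\oplus X_\emptyset\sim X_B$ for every $B$.

If $A\in\I$, there is a chain $C$ with first coordinate $1$ and $\lambda(C)=A$. The part of $U^0$ supported on $C$ is complemented and isometric to $V_A$. Hence $\ell_3(V_A)\ce U$, and so $U\oplus V_A\sim U$. Since $U$ is a summand of every $X_B$,
\begin{equation}
X_B\oplus V_A\sim X_B\qquad(A\in\I,\ B\subset\N).
\end{equation}
If $A\triangle B\in\I$, then (7) gives $X_A\sim X_{A\cap B}\sim X_B$. If $A\setminus(B\cup Z)\in\I$, it gives
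$$X_A\sim X_{A\cap(B\cup Z)}\ce X_B\oplus V_Z\ce X_B\oplus X_\emptyset\sim X_B.$$

For the converses, note that $H_j^A$ and $H_j^B$ are not $2j$-close when $j\in A\triangle B$. For $j\in Z$ this is Lemma 2.3, because $n_j>4(2j)^4$. For $j\notin Z$, exactly one of the two systems is zero. So $X_A\sim X_B$ implies $A\triangle B\in\I$, by Proposition 4.3(a). Finally, $H_j^A=\one$ and $H_j^B=0$ for $j\in A\setminus(B\cup Z)$. By Proposition 4.3(b), this set belongs to $\I$ if $X_A\ce X_B$. \cqd

\st{Corollary 4.5.} {\it There is a continuum of pairwise non-isomorphic, uniformly convex Banach spaces with $1$-unconditional bases which are complemented in each other. One of them is isomorphic to its square.}

\st{Proof.} Take $Z=\N$, let $\I$ be the ideal of finite sets, and choose one set $A$ from each of the $2^{\aleph_0}$ classes modulo $\I$. \cqd

\medskip

To pass to arbitrary analytic relations we use the ideals of Rosendal \cite{R}. We include the short argument, in the form we need.

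\st{Lemma 4.6.} {\it Let $R$ be an analytic quasi-order on a standard Borel space. There are a countably infinite set $\Lambda$, an analytic ideal $\mathcal J$ on $\Lambda$ containing the finite sets, and a Borel map $x\mapsto A_x\subset\Lambda$, such that $xRy$ if and only if $A_x\setminus A_y\in\mathcal J$.}

\st{Proof.} We may assume that $R$ is defined on $2^\omega$, where $\omega=\{0,1,\dots\}$. Sequences of equal length are added and compared coordinatewise. By a theorem of Louveau and Rosendal (\cite{LR}; it is restated in \cite{FLR}), there is a tree $\mathcal T$ on $2\times2\times\omega$ such that:

(i) $xRy$ if and only if some $\alpha\in\omega^\omega$ satisfies $(x|n,y|n,\alpha|n)\in\mathcal T$ for all $n$;

(ii) if $(u,v,s)\in\mathcal T$ and $s\le t$, then $(u,v,t)\in\mathcal T$;

(iii) $(u,u,s)\in\mathcal T$ for all $u,s$ of equal length;

(iv) if $(u,v,s),(v,w,t)\in\mathcal T$, then $(u,w,s+t)\in\mathcal T$.

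Let $\Lambda=\bigcup_{n\ge1}2^n\times\omega^n$, and let $A_x$ consist of the $(u,s)\in2^n\times\omega^n$, $n\ge1$, with $(u,x|n,s)\in\mathcal T$. Call $B\subset\Lambda$ {\em thin} if there is $\alpha\in\N^\omega$ such that $B$ contains no two elements $(u,s),(u,t)$ with $t\ge s+\alpha|n$, $n$ being their length. Singletons are thin, and the finite unions of thin sets form an analytic ideal $\mathcal J$.

Suppose that $xRy$, with a witness $\alpha$ which by (ii) we may take positive. If $(u,s)\in A_x$ and $t\ge s+\alpha|n$, then $(u,t)\in A_y$ by (iv) and (ii). So $A_x\setminus A_y$ is thin.

Conversely, suppose that $A_x\setminus A_y$ is covered by $m$ thin sets, and let $\alpha$ be the maximum of their witnesses. For each $n\ge1$, the $m+1$ pairs $(x|n,l\alpha|n)$, $0\le l\le m$, belong to $A_x$ by (iii). No two of them lie in the same thin set, so one of them is in $A_y$. By (ii), $(x|n,y|n,m\alpha|n)\in\mathcal T$. Hence $xRy$. \cqd

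\st{Theorem 4.7.} {\it Let $E$ be an analytic equivalence relation and $R\supset E$ an analytic quasi-order on a standard Borel space. There is a Borel map $x\mapsto Y_x$, whose values are spanned by subsequences of the $1$-unconditional basis of one uniformly convex space, such that
$$Y_x\sim Y_y\iff xEy,\qquad Y_x\ce Y_y\iff xRy.$$
In particular, every analytic equivalence relation is Borel reducible to isomorphism between uniformly convex spaces with unconditional bases which are all complemented in each other.}

\st{Proof.} Apply Lemma 4.6 to $E$ and to $R$, and identify the disjoint union of $\Lambda_E$ and $\Lambda_R$ with $\N$. Let $\I$ consist of the sets $A$ with $A\cap\Lambda_E\in\mathcal J_E$ and $A\cap\Lambda_R\in\mathcal J_R$. Put $Z=\Lambda_E$ and $A(x)=A_x^E\cup A_x^R$, and let $Y_x=X_{A(x)}$ be given by Theorem 4.4.

We have $A(x)\triangle A(y)\in\I$ exactly when $xEy$, $xRy$ and $yRx$. Since $E\subset R$, this is equivalent to $xEy$. Also $A(x)\setminus(A(y)\cup Z)=A_x^R\setminus A_y^R$, which belongs to $\I$ exactly when $xRy$. For the last assertion, let $R$ relate all pairs. \cqd

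\head{5. Some remarks and problems.}

\st{Remark 5.1.} By Corollary 4.5, the conclusion of Theorem 2.10 in \cite{FG} fails for general spaces with an unconditional basis. The corollary also limits Pe\l czy\'nski's decomposition method, by which $X\cs Y$, $X\sim X^2$ and $Y\sim Y^2$ imply $X\sim Y$. The assumption on $Y^2$ cannot be dropped, even for uniformly convex spaces with unconditional bases.

\medskip

Galego \cite{Ga} found a space whose finite powers are pairwise non-isomorphic and complemented in each other. This too can happen with an unconditional basis.

\st{Proposition 5.2.} {\it There is a uniformly convex space $Y$ with an unconditional basis such that $Y^a\cs Y^b$ and $Y^a\not\sim Y^b$ for all distinct $a,b\in\N$.}

\st{Proof.} Let $Y=X_\N$, with $Z$ and $\I$ as in Corollary 4.5. Then $Y^a\cs X_\emptyset^a\sim X_\emptyset$. Moreover
$$Y^a\sim X_\emptyset\oplus V_\N^a\sim X((G_{n_j}\oplus\one^a)_j).$$
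By Lemma 2.3 and Proposition 4.3(a), these spaces are pairwise non-isomorphic. \cqd

\medskip

Our method does not describe all the spaces $Y\cs X_\emptyset$. In particular it does not answer Problem 4.1 of \cite{FG}, which asks for a $\cs$-class with exactly $\aleph_0$ isomorphism classes. We also leave open the following two questions.

\st{Problem 5.3.} Is there a space with an unconditional basis which is isomorphic to its cube but not to its square?

\st{Problem 5.4.} Does every space with a symmetric basis have the SBP? Such spaces are isomorphic to their squares, so a $\cs$-class contains at most one of them up to isomorphism.

\head{6. Appendix.}

\st{Proof of Lemma 3.1.} Let $p>M$ be a large prime and let $I=\{1,\dots,M\}\times\mathbb Z_p$. Call {\em candidates} the $p^2$ sets
$$\{(x,ax+b):1\le x\le M\},\qquad a,b\in\mathbb Z_p.$$
Each point lies on $p$ candidates, and two points lie on at most one. Independently for each candidate, either put it in one of $\LL_0,\dots,\LL_n$ or discard it, the $n+2$ choices being equally likely. Then (a) always holds.

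Fix $k$, $D$ and $\pi$ as in (b), and let $d=|D|/|I|\ge\beta$. The mean of $|L\cap D|$ over all candidates $L$ is $dM$. Since $|L\cap D|\le M$, at least $\beta p^2/2$ candidates satisfy $|L\cap D|\ge dM/2$. At most $|D|\le Mp$ candidates contain both $i$ and $\pi(i)$ for some $i\in D$. So, if $p\ge4M/\beta$, there are at least $\beta p^2/4$ {\em good} candidates, meaning that
$$|L\cap D|\ge dM/2,\qquad \pi(L\cap D)\cap L=\emptyset.$$

Say that a candidate $L'$ is a {\em partner} of $L$ if $|\pi(L\cap D)\cap L'|\ge2$. A good candidate is not its own partner. Each $L$ has at most $M^2$ partners, since a partner is determined by two points of $\pi(L\cap D)$. Each $L'$ is a partner of at most $M^2$ candidates, since these contain two points of $\pi^{-1}(L')$, a set with at most $M$ elements.

Let $\mathcal N(L)$ consist of $L$ and its partners. By the bounds above, each $\mathcal N(L)$ meets at most $(M^2+1)^2$ sets of the same form, itself included. We can therefore select at least $\beta p^2/(4(M^2+1)^2)$ good candidates whose sets $\mathcal N(L)$ are pairwise disjoint.

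For a selected $L$, consider the event that $L$ is put in $\LL_k$ and all its partners are discarded. It has probability at least $(n+2)^{-M^2-1}$, and when it occurs $L$ satisfies the conclusion of (b). These events are independent. Hence (b) fails for $(k,D,\pi)$ with probability at most $\exp(-\kappa p^2)$, where $\kappa>0$ depends only on $n$, $M$ and $\beta$. There are at most $(n+1)(Mp+1)^{Mp}$ triples $(k,D,\pi)$. For large $p$, therefore, (b) holds for all of them with positive probability. In that case no $\LL_k$ is empty. \cqd

\st{Proof of Lemma 4.2.} We may assume that $\|u_j\|\le1$. Suppose that $J\notin\I$. Then there is an ultrafilter $\UU$ on $J$ containing no member of $\I$; in particular it is non-principal.

Put $y_j(t)=\|u_j(t)\|$, so that $\sum_ty_j(t)^3\le1$. Enumerate $\Delta_j$ as $t_j^1,t_j^2,\dots$ in such a way that $y_j(t_j^a)$ is non-increasing in $a$. Then $y_j(t_j^a)\le a^{-1/3}$. Define
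$$\xi_a=\lim_{j\to\UU}y_j(t_j^a),\qquad C_a=\{t\in\Delta:\ t\preceq t_j^a\hbox{ for $\UU$-almost all }j\}.$$
We have $\sum_a\xi_a^3\le1$. Any two elements of $C_a$ have a common successor, so $C_a$ is a chain and $\lambda(C_a)\in\I$. Define also
$$g_j(t)=\max_{t'\succeq t}y_j(t'),\qquad g(t)=\lim_{j\to\UU}g_j(t).$$
Fix $t\in\Delta$ and $b\in\N$. For $\UU$-almost all $j$, the indices $a\le b$ with $t\preceq t_j^a$ are exactly those with $t\in C_a$. For such $j$,
$$g_j(t)^3\le\frac1b+\sum_{a\le b,\ t\in C_a}y_j(t_j^a)^3.$$
Letting $j\to\UU$ and then $b\to\infty$ gives $g(t)^3\le\sum_{a:\,t\in C_a}\xi_a^3$. A chain meets $\Delta_j$ at most once, so
$$\sum_{t\in\Delta_j}g(t)^3\le\sum_{a:\ j\in\lambda(C_a)}\xi_a^3.$$
For each $b$, $\UU$-almost all $j$ lie outside $\lambda(C_1)\cup\dots\cup\lambda(C_b)$. Hence the right-hand side tends to $0$ along $\UU$.

Fix $m\in\N$. We can now choose $j_1<\dots<j_m$ in $J$, one after another, so that
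$$\sum_{t\in\Delta_{j_l}}g(t)^3<m^{-3},\qquad\sum_{t\in\supp y_{j_l}}g_{j_{l'}}(t)^3<m^{-3}\quad(l<l').$$
Indeed, $\supp y_{j_l}$ is finite, so the first inequality for $j_l$ implies the second for $\UU$-almost all choices of $j_{l'}$.

Let $y=\sum_ly_{j_l}$. To compute $\nu(y)$ it suffices to use non-empty chains contained in $\supp y$. If such a chain $C$ has least element $t$, with label $j_l$, then
$$\|y|_C\|_{\ell_2}\le y(t)+\sum_{l'>l}g_{j_{l'}}(t).$$
Disjoint chains have distinct least elements. By the triangle inequality in $\ell_3$,
$$\nu(y)\le\|y\|_{\ell_3}+\sum_{l'=1}^m\Big(\sum_{l<l'}\ \sum_{t\in\supp y_{j_l}}g_{j_{l'}}(t)^3\Big)^{1/3}\le m^{1/3}+m\cdot m^{-2/3}=2m^{1/3}.$$
But $\nu(y)=\|\sum_lu_{j_l}\|\ge\kappa m^{1/2}$, which is a contradiction for large $m$. \cqd

\end{document}
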